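\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\thit}{t_{\rm hit}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\capa}{{\rm cap}}
\newcommand{\var}{{\rm var}}
\newcommand{\cov}{{\rm cov}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}

\begin{document}

\begin{center}
{\bf UNIQUENESS OF THE GIANT COMPONENT IN THE VACANT SET\\
OF RANDOM WALK ON A FINITE TRANSITIVE GRAPH}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Simple random walk is run on a large finite vertex-transitive graph, up to $u$ times the mean hitting time of a vertex. We only assume that the relaxation time is negligible compared to this hitting time. We prove that, after extraction of a subsequence and for all $u$ outside a countable set, the unvisited vertices form at most one component of macroscopic volume. This component is equidistributed, and its density converges to a deterministic function of $u$, which either vanishes identically or tends to one as $u$ tends to zero. No condition on the degree, the growth or the expansion of the graphs is needed. The spectral assumption is necessary for the concentration of the density.
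\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article is about the number of macroscopic components in the set of vertices that a random walk on a finite graph has not yet visited. The subject began with the work \cite{BS} of Benjamini and Sznitman. On the torus $(\mathbb Z/N\mathbb Z)^d$, with $d$ large, they constructed at times $uN^d$, with $u$ small, a vacant component which comes close to every point and has density close to one. They left open whether further components of positive density may be present, see Remark 4.7 of \cite{BS}, and they proposed to look at the same problems on other graphs.

Much has since been learned for two families of graphs. On the torus, the local limit of the vacant set is described by the random interlacements of \cite{Sz}, see also \cite{SS}. Uniqueness of the giant component for small $u$ comes from \cite{TW}, \cite{DRS}, and the whole supercritical phase is now accessible through \cite{CT}, \cite{DGRST}, \cite{GRS}. These works rest on renormalization in $\mathbb Z^d$. On random regular graphs and on expanders of large girth, the giant component is analyzed in \cite{CTW}, \cite{CF}, by comparison with branching processes.

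For Bernoulli percolation, uniqueness of the supercritical giant component requires neither Euclidean geometry nor expansion. It holds on all finite transitive graphs of bounded degree. This was conjectured by Benjamini \cite{Be}, see also \cite{ABS}, and proved by Easo and Hutchcroft \cite{EH}. Their proof uses that the configuration outside an explored cluster is a fresh percolation. The vacant set has no such property, and it lacks finite energy as well. Our aim is to obtain for the vacant set a uniqueness theorem of comparable generality.

\medskip
Let us fix the setting. We denote by $G$ a finite connected vertex-transitive graph with at least two vertices, by $V$ its vertex set, by $o$ a vertex, and by $\Gamma$ the group of automorphisms. We write $X$ for simple random walk started from the uniform distribution, $X_{[0,t]}$ for its range up to time $[t]$, and $H_y$ for its entrance time in $y$. Let $0=\lambda_1<\lambda_2\le\dots\le\lambda_{|V|}\le 2$ be the eigenvalues of the identity minus the transition matrix, and set
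\begin{equation}\label{0.1}
\trel=\frac1{\lambda_2},\qquad \thit=\sum_{i\ge2}\frac1{\lambda_i}=E[H_o],\qquad r=\frac{\thit}{\trel}\ge 1 ,
\end{equation}
see Chapter 3 of \cite{AF} for the middle identity. For $B\subseteq V$, we list the densities $|C|/|V|$ of the connected components $C$ of $V\setminus B$ as $\rho_1(B)\ge\rho_2(B)\ge\dots$, and complete the list with zeros. We consider sequences $G_N$ of such graphs for which
\begin{equation}\label{0.2}
\lim_N r=\infty .
\end{equation}
One has $\thit\ge(|V|-1)/2$, and $\trel$ is at most twice the degree times the square of the diameter, see Chapter 13 of \cite{LePe}. For bounded degrees, (\ref{0.2}) thus holds as soon as the diameter is $o(|V|^{1/2})$. This covers for instance all transitive expanders, the tori with $d\ge3$, and the usual Cayley graphs of the finite Heisenberg and lamplighter groups.

Our main result is Theorem \ref{t4.1}. It states that under (\ref{0.2}), along a subsequence, there is a non-increasing function $\alpha$ on $(0,\infty)$ such that at every continuity point $u$ of $\alpha$,
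\begin{equation}\label{0.3}
\rho_1(X_{[0,u\thit]})\longrightarrow\alpha(u)\quad\mbox{and}\quad \rho_2(X_{[0,u\thit]})\longrightarrow0,\quad\mbox{in probability.}
\end{equation}
The subsequence only serves to make $\alpha$ well-defined. Along the full sequence we obtain
\begin{equation}\label{0.4}
\lim_N\int_0^\infty \Big(E\big[\rho_2(X_{[0,u\thit]})\big]+\var\big(\rho_1(X_{[0,u\thit]})\big)\Big)\,du=0 ,
\end{equation}
and when $|V|\to\infty$, Proposition \ref{p4.3} shows that (\ref{0.4}) is equivalent to (\ref{0.2}). The two other features of the giant component found in \cite{BS} have general counterparts as well. We show that
\begin{equation}\label{0.5}
\mbox{either $\alpha\equiv0$,\quad or}\quad\lim_{u\to0}\alpha(u)=1 ,
\end{equation}
and that the giant component has density $\alpha(u)$ inside any deterministic set which is not too small, for instance any set with many more than $\trel$ points.

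On the way we treat the vacant set of a Poisson cloud of killed walks, which is a finite volume version of random interlacements. For this model Theorem \ref{t3.5} gives uniqueness at {\it every} supercritical level.

\medskip
We should say what is not achieved here. For the single walk, we do not remove the countable set of possible jumps of $\alpha$. In particular we do not settle whether the giant component on the torus vanishes continuously at the critical level, although the corresponding problem for Bernoulli percolation has recently been solved, see \cite{WY} and the references there. Nor do we decide for which graphs $\alpha$ is non-zero.

\medskip
Here is an outline of the proof. In the Poisson model we look for a connected set $S$ with two properties. Its capacity should stay bounded, so that deleting all paths which meet $S$ barely affects the law of the component sizes. This deletion merges the components which meet $S$, and so at most one of them can be macroscopic. On the other hand, any two images of $S$ under $\Gamma$ should with high probability be joined by a macroscopic component. The two properties together force uniqueness.

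For the second property we consider the fraction of pairs of points, one in each image of $S$, which lie in a common macroscopic component. Its mean is bounded below thanks to the FKG inequality. When $S$ is built from level sets of the Green function, no single vertex has much influence on this fraction. We then need to know that small influences imply concentration. For independent bits this is Russo's approximate zero-one law \cite{Ru}. It does not apply here, because the independent variables are whole paths, and a few atypical long paths could decide the event. We prove a substitute in Theorem \ref{t2.1}. A theorem of Bourgain \cite{Fr} reduces it to the exclusion of such decisive tuples of paths. Exchanging the tail of a decisive path with that of a path which crosses it produces a new decisive tuple. This can be done at so many places that the result is incompatible with Parseval's identity.

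\medskip
The article is arranged as follows.

In Section 1 we define the Poisson model, construct the sets $S$, and compare the model with the walk.

In Section 2 we prove the approximate zero-one law.

In Section 3 we prove uniqueness for the Poisson model.

In Section 4 we return to the walk, and prove (\ref{0.3})--(\ref{0.5}) and the necessity of (\ref{0.2}).

\medskip
No constant in the text depends on the graph. The dependence of $V,\thit,r$ and similar objects on $N$ is left out of the notation.

\section{A Poisson cloud of killed walks}

This section introduces the model in which most of the work takes place. Lemma \ref{l1.1} provides the connected sets mentioned above, and Proposition \ref{p1.2} compares the model with the walk.

We begin with some notation. Let $Y$ be the continuous time walk with jump rate one, and $p_t(x,y)$ its transition probability. Choose eigenfunctions $\varphi_i$, orthonormal for the uniform distribution, with $\varphi_1=1$, so that $|V|p_t(x,y)=\sum_i e^{-\lambda_it}\varphi_i(x)\varphi_i(y)$. By transitivity, $\sum_{i\ge2}f(\lambda_i)\varphi_i(x)^2$ does not depend on $x$. Hence for $f\ge0$, by the Cauchy-Schwarz inequality,
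\begin{equation}\label{1.1}
\Big|\sum_{i\ge2}f(\lambda_i)\varphi_i(x)\varphi_i(y)\Big|\le\sum_{i\ge2}f(\lambda_i),\quad\mbox{with equality when $x=y$.}
\end{equation}
We also recall from Chapters 2 and 3 of \cite{AF} that
\begin{equation}\label{1.2}
E_x[H_y]=\thit-\sum_{i\ge2}\lambda_i^{-1}\varphi_i(x)\varphi_i(y)\quad(\le2\thit).
\end{equation}
We define
\begin{equation}\label{1.3}
n=r^{1/10},\qquad \ell=\thit/n,\qquad a=\thit/n^2 .
\end{equation}
Let $Q_x$ be the law of the finite sequence of sites visited by $Y$, started at $x$ and killed at an independent exponential time of mean $\ell$. This is a discrete time walk which is killed with probability $1/(\ell+1)$ before each step. We set
\begin{equation}\label{1.4}
\nu=\frac n{|V|}\sum_{x\in V}Q_x,\qquad \capa(S)=\nu(\gamma\cap S\neq\emptyset),\qquad g(x,y)=Q_x[y\in\gamma].
\end{equation}
Here and below, a path $\gamma$ stands for its range in set operations. The {\it cloud at level $u$} is a Poisson process of paths with intensity $u\nu$, and $I^u$ denotes the union of their ranges. The levels are coupled so that $I^u$ increases with $u$.

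Put $Z(x,y)=|V|\int_0^\infty e^{-t/\ell}p_t(x,y)dt=\ell+\sum_{i\ge2}(\lambda_i+1/\ell)^{-1}\varphi_i(x)\varphi_i(y)$. Then $g(x,y)=Z(x,y)/Z(o,o)$, so $g$ is symmetric. For $i\ge2$ we have
\[
0\le\lambda_i^{-1}-(\lambda_i+1/\ell)^{-1}\le \lambda_i^{-1}\trel/\ell=n^{-9}\lambda_i^{-1}.
\]
With (\ref{1.1}) and (\ref{1.2}), this shows that $\thit\le Z(o,o)\le(1+1/n)\thit$ and that
\begin{equation}\label{1.5}
\big|g(x,y)-1+E_x[H_y]/\thit\big|\le3/n .
\end{equation}
Since $\sum_yZ(x,y)=|V|\ell$, we also find
\begin{equation}\label{1.6}
\kappa\stackrel{\rm def}{=}\capa(\{x\})=\frac n{|V|}\sum_yg(x,y)=\frac{\thit}{Z(o,o)}\in\Big[\frac12,1\Big].
\end{equation}
The Markov property gives
\begin{equation}\label{1.7}
g(x,z)\ge g(x,y)\,g(y,z),\qquad \nu(x\in\gamma,\;y\in\gamma)\le2g(x,y).
\end{equation}
For $K\ge1$ we introduce the level set $L_K(x)=\{y:\,g(x,y)\ge1/K\}$. Its cardinality does not depend on $x$, and we denote it by $|L_K|$. By (\ref{1.6}),
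\begin{equation}\label{1.8}
|L_K|\le K|V|/n .
\end{equation}

\begin{lemma}\label{l1.1}
Let $K\ge1$, and let $J\ge1$ be an integer with $JK^2<n$. There is a connected set $S\ni o$ such that $\capa(S)\le JK^2$ and $|S|\ge J|L_K|$.
\end{lemma}

\begin{proof}
For $y\ne x$, the positive number $g(y,x)$ equals $\ell/(\ell+1)$ times the average of $g(\cdot,x)$ over the neighbors of $y$. Some neighbor therefore has a strictly larger value, and it follows that the level sets are connected. A path which enters $L_{K^2}(x)$ goes on to visit $x$ with probability at least $K^{-2}$, so that $\capa(L_{K^2}(x))\le K^2$.

Let $x_1=o$. Given $x_1,\dots,x_j$, with $j\le J$, the set $S_j=\bigcup_{i\le j}L_{K^2}(x_i)$ has capacity at most $jK^2<n=\capa(V)$. We can thus choose $x_{j+1}\notin S_j$ adjacent to $S_j$. The set $S=S_J$ is connected. By the first inequality of (\ref{1.7}), its subsets $L_K(x_i)$, $i\le J$, are disjoint.
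\end{proof}

We turn to the comparison with the walk.

\begin{proposition}\label{p1.2}
Let $0<u<v$ and $\e>0$. If $r\ge r_0(u,v,\e)$, then for every increasing function $F$ from the subsets of $V$ to $[0,1]$,
\begin{equation}\label{1.9}
E[F(I^u)]\le E[F(X_{[0,v\thit]})]+\e,\qquad E[F(X_{[0,u\thit]})]\le E[F(I^v)]+\e .
\end{equation}
\end{proposition}

\begin{proof}
For random sets, write $A\preceq_\delta B$ when $E[F(A)]\le E[F(B)]+\delta$ for all $F$ as above. This relation is preserved when an independent set is added to both sides. Let $Y,Y'$ be independent stationary walks, and $R(t),R'(t)$ their ranges up to time $t$. We claim that for $s,t\ge0$, with $\delta=2n^{-3}$,
\begin{align}
R(s)\cup R'(t)&\preceq_\delta R(s+t+a),\label{1.10}\\
R(s+t)&\preceq_\delta R(s+a)\cup R'(t+a).\label{1.11}
\end{align}
Both claims rest on the bound
\begin{equation}\label{1.12}
\sum_{i\ge2}(\lambda_ia)^{-2}\le\thit\trel/a^2=n^{-6}.
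\end{equation}
As $e^{-z}\le z^{-2}$, (\ref{1.1}) and (\ref{1.12}) give $\big||V|p_a(x,y)-1\big|\le n^{-6}$. Discarding the time interval $(s,s+a)$, we obtain (\ref{1.10}).

For (\ref{1.11}), consider
\[
W=\frac{|V|}{a^2}\int_0^a\!\!\int_0^a1\{Y_{s+\sigma}=Y'_{\sigma'}\}\,d\sigma\,d\sigma' .
\]
It has mean one, and by reversibility
\[
E[W^2]=a^{-4}\sum_{i\ge1}\Big(\int_0^a\!\!\int_0^ae^{-\lambda_i|\sigma_1-\sigma_2|}d\sigma_1d\sigma_2\Big)^2\le1+4\sum_{i\ge2}(\lambda_ia)^{-2}.
\]
Hence $E|W-1|\le\delta$. Conditionally on $Y_{s+\sigma}=Y'_{\sigma'}$, follow $Y$ up to time $s+\sigma$, and then $Y'$ from time $\sigma'$ to time $t+a$. The result is a stationary walk of duration at least $s+t$. Therefore
\[
E\big[W\,F\big(R(s+a)\cup R'(t+a)\big)\big]\ge E[F(R(s+t))],
\]
and (\ref{1.11}) follows.

By induction on $m\ge1$, we get for independent copies $R_i$ and $t_i\ge0$,
\begin{equation}\label{1.13}
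\bigcup_{i\le m}R_i(t_i)\preceq_{m\delta}R\Big(\sum_{i\le m}(t_i+a)\Big),\qquad
R\Big(a+\sum_{i\le m}t_i\Big)\preceq_{m\delta}\bigcup_{i\le m}R_i(t_i+2a).
\end{equation}
Now $I^w$ has the law of $\bigcup_{i\le M}R_i(\zeta_i)$, where $M$ is Poisson with mean $wn$ and the $\zeta_i$ are independent exponential variables with mean $\ell$. The variable $\sum_{i\le M}\zeta_i/\thit$ has mean $w$ and variance $2w/n$. Moreover $E[Ma]=w\thit/n$ and $E[M\delta]=2wn^{-2}$. We condition on $M$ and the $\zeta_i$ and apply (\ref{1.13}), keeping for its second part only the indices with $\zeta_i\ge2a$. This proves (\ref{1.9}) with $Y$ in place of $X$, for all $u<v$. Finally $\thit\ge r/2$, so the number of jumps of $Y$ up to time $w\thit$, divided by $\thit$, tends to $w$ in probability as $r\to\infty$. Using an intermediate level, we obtain (\ref{1.9}).
\end{proof}

\section{An approximate zero-one law}

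In this section we show that a monotone function of $I^u$ on which each vertex has little influence is concentrated at most levels, see Corollary \ref{c2.4}.

Let $\gamma_x$ denote a path with law $\nu(\,\cdot\,|\,x\in\gamma)$, independent of the cloud. After its first visit to $x$ it has law $Q_x$. For a monotone function $F$ from the subsets of $V$ to $[0,1]$, the {\it influence} of $x$ at level $u$ is
\begin{equation}\label{2.1}
b_u(F,x)=\big|E[F(I^u\cup\gamma_x)]-E[F(I^u)]\big| .
\end{equation}
Let $N_S$ be the number of paths of the cloud which meet $S$, and write $N_x$ for $N_{\{x\}}$. The Mecke formula, see Chapter 4 of \cite{LaPe}, gives for any function $\psi$
\begin{equation}\label{2.2}
u\kappa\,E[\psi(I^u\cup\gamma_x)]=E[N_x\,\psi(I^u)].
\end{equation}

\begin{theorem}\label{t2.1}
For each $K\ge4$ there is a $\delta(K)>0$ with the following property. Let $\cA$ be an increasing family of subsets of $V$, and $p(u)=P[I^u\in\cA]$. If
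\begin{equation}\label{2.3}
1/K\le u\le K,\qquad p(u)(1-p(u))\ge1/K,\qquad p'(u)\le K,
\end{equation}
then $\max_xb_u(1_\cA,x)\ge\delta(K)$.
\end{theorem}

The proof uses a theorem of Bourgain, from the appendix of \cite{Fr}. For the version on general product spaces which follows, see Theorem 10.47 of \cite{OD} and the deduction which accompanies it in Section 10.5.

\medskip\noindent
{\bf Bourgain's theorem.} {\it For each $K'\ge1$ there are an integer $k_0$ and an $s_0>0$ with the following property. Let $\omega_1,\dots,\omega_m$ be i.i.d.\ with values in a finite set, and let $f$ be a $\{0,1\}$-valued function of these variables, with
\[
\var(f)\ge1/K',\qquad \sum_iE\big[\var(f\,|\,\omega_j,\,j\ne i)\big]\le K'.
\]
Then with probability at least $s_0$, there is a set $T$ of at most $k_0$ indices such that $\big|E[f\,|\,\omega_i,\,i\in T]-E[f]\big|\ge s_0$.}

\medskip
We prepare the proof of Theorem \ref{t2.1} with two lemmas. Fix $\cA$ and $u$ as in (\ref{2.3}), and set
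\begin{equation}\label{2.4}
\delta=\max_xb_u(1_\cA,x),\qquad \beta(B)=P[I^u\cup B\in\cA]-p(u),\qquad \chi(s)=\sqrt{(1+2K)s}.
\end{equation}
The function $\beta$ is increasing and $\beta(\emptyset)=0$. The first lemma says that when $\delta$ and $\beta(B)$ are small, adding to $B$ a typical path through any prescribed vertex keeps $\beta$ small.

\begin{lemma}\label{l2.2}
For all $B\subseteq V$ and $x\in V$, one has $E[\beta(B\cup\gamma_x)]\le\chi(\beta(B))+\delta$.
\end{lemma}

\begin{proof}
The function $\psi(I)=1\{I\cup B\in\cA\}-1\{I\in\cA\}$ takes values in $\{0,1\}$, and $E[\psi(I^u)]=\beta(B)$. We have
\[
E[\beta(B\cup\gamma_x)]=E[\psi(I^u\cup\gamma_x)]+b_u(1_\cA,x).
\]
By (\ref{2.2}) and the Cauchy-Schwarz inequality, the first term on the right is at most $(1+1/(u\kappa))^{1/2}\beta(B)^{1/2}$. Since $u\kappa\ge1/(2K)$, the claim follows.
\end{proof}

For $j\ge1$ and $s>0$, we define the set of {\it decisive} $j$-tuples of paths
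\begin{equation}\label{2.5}
\cH_j(s)=\Big\{(\gamma_1,\dots,\gamma_j):\ \beta\Big(\bigcup_i\gamma_i\Big)\ge s,\ \ \beta\Big(\bigcup_{i\ne h}\gamma_i\Big)\le2^{-j-1}s\ \mbox{ for all }h\le j\Big\}.
\end{equation}

\begin{lemma}\label{l2.3}
$\nu^{\otimes j}(\cH_j(s))\le4\,j!\,K^js^{-2}$.
\end{lemma}

\begin{proof}
The Fock space identity, Theorem 18.6 of \cite{LaPe}, applied to $1\{I^u\in\cA\}$, reads
\[
p(u)(1-p(u))=\sum_{j\ge1}\frac{u^j}{j!}\int f_j^2\,d\nu^{\otimes j},
\]
where
\[
f_j(\gamma_1,\dots,\gamma_j)=\sum_{T\subseteq\{1,\dots,j\}}(-1)^{j-|T|}\beta\Big(\bigcup_{i\in T}\gamma_i\Big).
\]
It remains to observe that $f_j\ge s/2$ on $\cH_j(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.1}]
We argue by contradiction, and consider a sequence of graphs, levels and families which satisfy (\ref{2.3}) and for which $\delta\to0$. Unless otherwise stated, limits refer to this sequence. Let $\cB_k(s)$ be the event that the cloud contains a collection of at most $k$ paths whose union $B$ satisfies $\beta(B)\ge s$.

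\medskip\noindent
{\it Step 1: there are decisive tuples.} For a fixed term of the sequence, write $I^u$ as the union of $m$ independent copies $\omega_i$ of $I^{u/m}$, and let $f=1\{I^u\in\cA\}$. Comparing $f$ with its value when $\omega_i$ is replaced by the empty set, we find
\[
\sum_iE\big[\var(f\,|\,\omega_j,\,j\ne i)\big]\le m\big(p(u)-p(u-u/m)\big),
\]
which is at most $2K^2$ for large $m$. We apply Bourgain's theorem with $K'=2K^2$ and let $m\to\infty$. The probability that one of the $m$ clouds contains two paths tends to zero. For $|T|\le k_0$, the difference $E[f\,|\,\omega_i,\,i\in T]-E[f]$ is within $k_0un/m$ of $\beta(\bigcup_{i\in T}\omega_i)$. Hence $P[\cB_{k_0}(s_0/2)]\ge s_0$.

Let $k\ge1$ be the smallest integer such that $\limsup P[\cB_k(s)]>0$ for some $s>0$. We fix such an $s$, and pass to a subsequence along which $P[\cB_k(s)]$ is bounded away from zero. By minimality of $k$, there is a positive sequence $\e\to0$ with $P[\cB_{k-1}(\e)]\to0$.

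We write $k$-tuples as $(\bar\gamma,\gamma)$, where $\bar\gamma=(\gamma_1,\dots,\gamma_{k-1})$. We denote by $A$ the union of the paths of $\bar\gamma$, and by $A_h$ the same union with $\gamma_h$ left out. When $k=1$, $A$ is empty and the conditions involving $h$ are void. Let
\begin{equation}\label{2.6}
\cT=\big\{(\bar\gamma,\gamma):\ \beta(A\cup\gamma)\ge s,\ \ \beta(A)\le\e,\ \ \beta(A_h\cup\gamma)\le\e\ \mbox{ for all }h<k\big\}.
\end{equation}
When $\e<s$, the cloud contains an element of $\cT$ on the event $\cB_k(s)\setminus\cB_{k-1}(\e)$. The expected number of such elements is $u^k\nu^{\otimes k}(\cT)$. So there is a constant $m_0>0$ such that eventually
\begin{equation}\label{2.7}
\nu^{\otimes k}(\cT)\ge2m_0 .
\end{equation}

We now fix an integer $M$, and numbers $0<s_1<\dots<s_{M+1}=2^{-k-2}s$ with $\chi(s_i)\le s_{i+1}/4$ for $i\le M$. For $i\le M$ we define
\begin{equation}\label{2.8}
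\tau_i=\tau_i(\bar\gamma,\gamma)=\inf\{t\ge0:\ \beta(A\cup\gamma[0,t])\ge s_i\}.
\end{equation}
Given $\bar\gamma$, this is a stopping time for $\gamma$, and it is finite on $\cT$. We denote by $\gamma^+$ the part of $\gamma$ from time $\tau_i$ on.

\medskip\noindent
{\it Step 2: the part $\gamma^+$ does not suffice.} Let $\e'=(\chi(\e)+\delta)^{1/2}$, which tends to zero. We claim that for each $i\le M$, eventually,
\begin{equation}\label{2.9}
\nu^{\otimes k}(\cT_i)\ge m_0,\quad\mbox{where }\ \cT_i=\cT\cap\{\beta(A\cup\gamma^+)\le\e'\}.
\end{equation}
Let $\cP$ be the set of tuples for which $\tau_i<\infty$, and $\beta(B)\le\e$ for each of the $k$ sets
\[
B=A,\qquad B=A_h\cup\gamma[0,\tau_i],\quad h<k.
\]
It contains $\cT$, and it is determined by $\bar\gamma$ and by $\gamma$ stopped at $\tau_i$. Given these data, $\gamma^+$ has law $Q_x$, with $x=\gamma(\tau_i)$, so its range is stochastically dominated by that of $\gamma_x$. By Lemma \ref{l2.2} and Markov's inequality, on $\cP$, with conditional probability at least $1-k\e'$, all $k$ sets satisfy $\beta(B\cup\gamma^+)\le\e'$. Once $\e'\le2^{-k-1}s_i$, this event implies $(\bar\gamma,\gamma)\in\cH_k(s_i)$. Lemma \ref{l2.3} thus shows that $\nu^{\otimes k}(\cP)$ remains bounded. Consequently
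\[
\nu^{\otimes k}(\cT\setminus\cT_i)\le k\e'\,\nu^{\otimes k}(\cP)\longrightarrow0,
\]
and (\ref{2.9}) follows from (\ref{2.7}).

\medskip\noindent
{\it Step 3: exchange of tails.} Consider the set of $(k+1)$-tuples $(\bar\gamma,\gamma,\xi)$ such that $\tau_i<\infty$ and $\xi$ visits $x=\gamma(\tau_i)$. Cut $\gamma$ at time $\tau_i$, cut $\xi$ at its first visit to $x$, and exchange the two tails. This produces a path $\gamma'$ which begins like $\gamma$, and a path $\xi'$ which ends with $\gamma^+$. Neither cutting time is affected, so the map is an involution of this set. It preserves $\nu^{\otimes(k+1)}$, because the two starting points and the total number of steps are unchanged.

Fix $(\bar\gamma,\gamma)\in\cT_i$, and let $\xi$ have the law of $\gamma_x$. Since $\gamma'\cup\xi'=\gamma\cup\xi$, we have $\beta(A\cup\gamma'\cup\xi')\ge s$. Moreover $\beta(A\cup\gamma')\ge s_i$. When $\e<s_i$ we also know that $\beta(A\cup\gamma[0,\tau_i))<s_i$, including in the case $\tau_i=0$. Lemma \ref{l2.2} now yields
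\begin{align*}
E[\beta(A\cup\gamma')]&\le E[\beta(A\cup\gamma[0,\tau_i)\cup\xi)]\le s_{i+1}/4+\delta,\\
E[\beta(A\cup\xi')]&\le E[\beta(A\cup\gamma^+\cup\xi)]\le\chi(\e')+\delta,\\
E[\beta(A_h\cup\gamma'\cup\xi')]&=E[\beta(A_h\cup\gamma\cup\xi)]\le\chi(\e)+\delta,\quad\mbox{for }h<k .
\end{align*}
The last two bounds tend to zero. Eventually, with probability at least $1/2$ over $\xi$, the tuple $(\bar\gamma,\gamma',\xi')$ therefore lies in
\begin{equation}\label{2.10}
\cH_{k+1}(s)\cap\{s_i\le\beta(A\cup\gamma')<s_{i+1}\}.
\end{equation}
By (\ref{2.9}) and (\ref{1.6}), this set has measure at least $m_0\kappa/2\ge m_0/4$. The sets (\ref{2.10}), for $i=1,\dots,M$, are disjoint. Lemma \ref{l2.3} then gives
\[
Mm_0/4\le4(k+1)!\,K^{k+1}s^{-2}.
\]
As $M$ was arbitrary, we have reached a contradiction.
\end{proof}

The next sections use the theorem in the following form.

\begin{corollary}\label{c2.4}
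For $0<u<v$ and $\e>0$, there is a $\delta>0$ such that every monotone function $F$ with values in $[0,1]$, for which $b_w(F,x)\le\delta$ for all $x\in V$ and $w\in[u,v]$, satisfies
\begin{equation}\label{2.11}
\int_u^v\var(F(I^w))\,dw\le\e .
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $F$ is increasing. For $s\in[0,1]$, let $p_s(w)=P[F(I^w)>s]$. By convexity of the variance, $\var(F(I^w))\le\int_0^1p_s(w)(1-p_s(w))\,ds$. Take $K\ge\max(4,1/u,v)$. In the rectangle $[u,v]\times[0,1]$, the points $(w,s)$ with $p_s'(w)>K$ have area at most $1/K$. Those with $P[s-\sqrt\delta<F(I^w)\le s]>\delta^{1/4}$ have area at most $v\delta^{1/4}$. At any other point, Markov's inequality gives
\[
b_w(1\{F>s\},x)=P[F(I^w)\le s<F(I^w\cup\gamma_x)]\le\delta^{1/4}+\delta^{1/2}.
\]
If this is smaller than $\delta(K)$, then $p_s(w)(1-p_s(w))<1/K$ by Theorem \ref{t2.1}. The integral in (\ref{2.11}) is then at most $(1+v)/K+v\delta^{1/4}$. We choose $K$ large, and then $\delta$ small.
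\end{proof}

\section{Uniqueness for the Poisson cloud}

Our goal in this section is Theorem \ref{t3.5}, which excludes a second macroscopic component of $V\setminus I^u$ at all supercritical levels. Lemma \ref{l3.2} and Proposition \ref{p3.4} supply the two properties of the set $S$ which were announced in the Introduction.

For $B\subseteq V$, we write $y\leftrightarrow z$ when $y$ and $z$ lie in the same component of $V\setminus B$. We denote by $\rho(y,B)$ the density of the component of $y$, with $\rho(y,B)=0$ for $y\in B$. The function
\begin{equation}\label{3.1}
\Phi(B)=\sum_i\rho_i(B)^2=|V|^{-2}\sum_{y,z}1\{y\leftrightarrow z\}
\end{equation}
is decreasing, $\Gamma$-invariant and $[0,1]$-valued. From the second expression we see that
\begin{equation}\label{3.2}
\begin{array}{l}
\mbox{if $B\subseteq B'$, and two distinct components of $V\setminus B'$ of density at least $\eta$}\\
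\mbox{lie in one component of $V\setminus B$, then $\Phi(B)-\Phi(B')\ge2\eta^2$.}
\end{array}
\end{equation}

We start with a bound on the influences of spatial averages.

\begin{lemma}\label{l3.1}
Let $F_y$, $y\in V$, be decreasing $[0,1]$-valued functions with $F_{\theta y}(\theta B)=F_y(B)$ for all $\theta\in\Gamma$. Let $u,\delta>0$ and $K\ge\max(1,4/(u\delta^2))$. Then for all non-empty $S\subseteq V$ and $x\in V$,
\begin{equation}\label{3.3}
b_u\Big(\frac1{|S|}\sum_{y\in S}F_y,\;x\Big)\le\delta+\frac{K|L_K|}{|S|}.
\end{equation}
In particular, any $\Gamma$-invariant decreasing $[0,1]$-valued function $F$ satisfies
\begin{equation}\label{3.4}
b_u(F,x)\le\delta+K^2/n .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$, and let $D=\{x:\,b_u(F_y,x)\ge\delta\}$. By (\ref{2.2}), we have $u\kappa\,b_u(F_y,x)=-\cov(F_y(I^u),N_x)$. We sum over $x\in D$, and use the Cauchy-Schwarz inequality, the bound $\var(F_y(I^u))\le1/4$, and (\ref{1.7}). This gives
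\[
(u\kappa\delta|D|)^2\le\frac14\,\var\Big(\sum_{x\in D}N_x\Big)\le\frac u2\sum_{x,x'\in D}g(x,x')\le\frac u2\Big(\frac{|D|^2}K+|D|\,|L_K|\Big).
\]
The left-hand side is at least $u|D|^2/K$, whence $|D|\le K|L_K|$. The set of pairs $(x,y)$ with $b_u(F_y,x)\ge\delta$ is $\Gamma$-invariant. Counting it in two ways, we see that for each $x$ there are exactly $|D|$ such vertices $y$. This proves (\ref{3.3}). For (\ref{3.4}), take $F_y=F$ and $S=V$, and use (\ref{1.8}).
\end{proof}

The next lemma takes the place of the finite energy property. It is in the spirit of the argument of Aizenman, Kesten and Newman \cite{AKN}, in that the rate at which large components merge is bounded by a fluctuation.

\begin{lemma}\label{l3.2}
Let $S$ be connected and $u,\eta>0$. The probability that $S$ meets two distinct components of $V\setminus I^u$ of density at least $\eta$ is at most
\begin{equation}\label{3.5}
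\eta^{-2}\,e^{u\,\capa(S)}\,\capa(S)\,(u/n)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $t\in[0,1]$, keep each path of the cloud which meets $S$ with probability $t$, keep all the other paths, and let $I_t$ be the resulting union. Then $I_1=I^u$, and $S$ is disjoint from $I_0$. By (\ref{3.2}), the probability in question is at most $(2\eta^2)^{-1}E[\Phi(I_0)-\Phi(I_1)]$. Differentiation of the Poisson weights gives
\[
-\frac d{dt}E[\Phi(I_t)]=u\int_{\gamma\cap S\ne\emptyset}E[\Phi(I_t)-\Phi(I_t\cup\gamma)]\,\nu(d\gamma).
\]
The variable under the expectation is non-negative. The law of the thinned cloud has density $t^{N_S}e^{(1-t)u\,\capa(S)}\le e^{u\,\capa(S)}$ with respect to that of the original one. For $t=1$, the right-hand side equals $-\cov(\Phi(I^u),N_S)$, by the Mecke formula. Thus
\begin{equation}\label{3.6}
E[\Phi(I_0)-\Phi(I_1)]\le e^{u\,\capa(S)}\,|\cov(\Phi(I^u),N_S)| .
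\end{equation}
Since $\Phi$ is invariant, $N_S$ can be replaced in this covariance by $\overline N=|\Gamma|^{-1}\sum_\theta N_{\theta S}$. For any $y$, the average over $\theta'\in\Gamma$ of $Q_y[\gamma\cap\theta'S\ne\emptyset]$ equals $\capa(S)/n$, by transitivity. We distinguish which of two sets is visited first and apply the Markov property, to find
\[
\var(\overline N)=\frac u{|\Gamma|^2}\sum_{\theta,\theta'}\nu(\gamma\cap\theta S\ne\emptyset,\ \gamma\cap\theta'S\ne\emptyset)\le\frac{2u\,\capa(S)^2}n .
\]
The claim follows from (\ref{3.6}) and the Cauchy-Schwarz inequality.
\end{proof}

Supercriticality of a level $v$ will be expressed by the condition
\begin{equation}\label{3.7}
P[\rho(o,I^v)\ge\eta]\ge\eta .
\end{equation}
The following lemma adapts an argument which is known for Bernoulli percolation, and is attributed to Schramm, see \cite{Be}, \cite{EH}.

\begin{lemma}\label{l3.3}
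Under (\ref{3.7}), there is a $c=c(v,\eta)>0$ such that for all $y,z\in V$,
\begin{equation}\label{3.8}
P[y\leftrightarrow z\mbox{ in }V\setminus I^v,\ \rho(y,I^v)\ge\eta]\ge c .
\end{equation}
\end{lemma}

\begin{proof}
Let $c'=\min(\eta^2/2,e^{-2v})$. Form an auxiliary graph on $V$ by joining $y$ and $z$ when $P[y\leftrightarrow z]\ge c'$. Neighbors in $G$ are joined, since both are vacant with probability at least $e^{-2v}$. The auxiliary graph is therefore connected. By (\ref{3.7}), the average over $z$ of $P[y\leftrightarrow z]$ is at least $\eta^2$, so each of its balls of radius one has at least $\eta^2|V|/2$ points. The balls around every third vertex of a geodesic are disjoint, so its diameter is at most $6/\eta^2$. All the events involved are decreasing functions of the cloud. The Harris-FKG inequality, Theorem 20.4 of \cite{LaPe}, gives (\ref{3.8}) with $c=\eta\,(c')^{6/\eta^2}$.
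\end{proof}

We now improve this lower bound to a probability close to one, by replacing the two points with sets of bounded capacity.

\begin{proposition}\label{p3.4}
For $0<u<v$ and $\eta,\e>0$, there are finite constants $D$ and $r_0$ with the following property. If $r\ge r_0$ and (\ref{3.7}) holds, there is a connected set $S\ni o$ with $\capa(S)\le D$, such that for all $\theta,\theta'\in\Gamma$,
\begin{equation}\label{3.9}
P\big[\mbox{a component of $V\setminus I^u$ of density $\ge\eta$ meets $\theta S$ and $\theta'S$}\big]\ge1-\e .
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta\in(0,1)$, to be chosen below, and set $K=\max(1,4/(u\delta^2))$, $J=\lceil K/\delta\rceil$, $D=JK^2$. We take $r_0$ so large that $n>D$, and hence $K^2/n\le\delta$. Let $S$ be the set of Lemma \ref{l1.1}, so that $K|L_K|/|S|\le\delta$. We define the decreasing functions
\[
F_y(B)=1\{\rho(y,B)\ge\eta\},\qquad F_{y,z}(B)=F_y(B)\,1\{y\leftrightarrow z\},\qquad F=\frac1{|S|^2}\sum_{y\in\theta S,\,z\in\theta'S}F_{y,z}.
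\]
The event in (\ref{3.9}) is $\{F(I^u)>0\}$.

Suppose that $B\subseteq B'$, $F_{y,z}(B)=1$ and $F_{y,z}(B')=0$. Then either $F_y(B')=0$, or $F_z(B')=0$, or we are in the situation of (\ref{3.2}). For all $B\subseteq B'$ we thus have
\[
F_{y,z}(B)-F_{y,z}(B')\le\big(F_y(B)-F_y(B')\big)+\big(F_z(B)-F_z(B')\big)+\frac{\Phi(B)-\Phi(B')}{2\eta^2}.
\]
We average over $y$ and $z$, and apply Lemma \ref{l3.1} to the three terms. The outcome is
\begin{equation}\label{3.10}
b_w(F,x)\le(4+\eta^{-2})\,\delta,\quad\mbox{for all $x\in V$ and $w\in[u,v]$.}
\end{equation}
Let $c$ be as in Lemma \ref{l3.3}. By Corollary \ref{c2.4}, if $\delta$ is small enough in terms of $u,v,\eta,\e$, there is a $w\in[u,v]$ with $\var(F(I^w))\le\e c^2$. Also $E[F(I^w)]\ge E[F(I^v)]\ge c$. By Chebyshev's inequality,
\[
P[F(I^u)=0]\le P[F(I^w)=0]\le\e . \qedhere
\]
\end{proof}

\begin{theorem}\label{t3.5}
For $0<u<v$ and $\eta,\e>0$, there is an $r_1<\infty$ such that when $r\ge r_1$ and (\ref{3.7}) holds,
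\begin{equation}\label{3.11}
P[\rho_2(I^u)\ge\e]\le\e .
\end{equation}
\end{theorem}

\begin{proof}
Take $S$ and $D$ from Proposition \ref{p3.4}, with $\e^3/2$ in place of $\e$. Let $\theta,\theta'$ be uniform in $\Gamma$, independent of each other and of the cloud. With probability at least $\e^2P[\rho_2(I^u)\ge\e]$, the points $\theta o$ and $\theta'o$ lie in distinct components of density at least $\e$. If the event in (\ref{3.9}) occurs as well, the component which it provides differs from at least one of these two. Then $\theta S$ or $\theta'S$ meets two distinct components of density at least $\e\wedge\eta$. With Lemma \ref{l3.2} we obtain
\[
\e^2\,P[\rho_2(I^u)\ge\e]\le\e^3/2+2(\e\wedge\eta)^{-2}e^{uD}D\,(u/n)^{1/2}.
\]
The last term is at most $\e^3/2$ when $r$ is large.
\end{proof}

\section{The giant component left by the walk}

We now carry the results of Section 3 over to the walk and prove the main theorem. We then show that (\ref{0.2}) cannot be dispensed with.

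Given a sequence of graphs, we say that a sequence of sets $S_N\subseteq V$ is {\it large} when
\begin{equation}\label{4.1}
\lim_N\ |S_N|\,\big/\,\big|\{y:\,E_o[H_y]\le(1-1/K)\thit\}\big|=\infty,\quad\mbox{for every $K\ge1$.}
\end{equation}
By (\ref{1.1}) and (\ref{1.2}),
\[
\sum_y\big(1-E_o[H_y]/\thit\big)^2=|V|\,\thit^{-2}\sum_{i\ge2}\lambda_i^{-2}\le|V|/r\le4\trel .
\]
So (\ref{4.1}) holds when $|S_N|\,r/|V|\to\infty$, and in particular when $|S_N|/\trel\to\infty$.

\begin{theorem}\label{t4.1}
Every sequence of finite connected vertex-transitive graphs which satisfies (\ref{0.2}) has a subsequence along which the following holds, for some non-increasing function $\alpha:(0,\infty)\to[0,1]$.

\smallskip\noindent
{\rm i)} At each continuity point $u$ of $\alpha$, one has in probability
\[
\rho_1(X_{[0,u\thit]})\to\alpha(u)\quad\mbox{and}\quad\rho_2(X_{[0,u\thit]})\to0 .
\]

\noindent
{\rm ii)} If moreover $\alpha(u)>0$, if $C$ denotes a largest component of $V\setminus X_{[0,u\thit]}$, and if the deterministic sequence $S_N$ is large, then $|C\cap S_N|/|S_N|\to\alpha(u)$ in probability.

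\smallskip\noindent
{\rm iii)} Either $\alpha\equiv0$, or $\alpha(u)\to1$ as $u\to0$.

\smallskip\noindent
In addition, (\ref{0.4}) holds along the full sequence.
\end{theorem}

The functions $u\mapsto E[\rho_1(I^u)]$ are non-increasing. By Helly's theorem we can pass to a subsequence along which they converge pointwise, and we let $\alpha$ be the limit. The transfer to the walk goes through the next lemma.

\begin{lemma}\label{l4.2}
Let $u$ be a continuity point of $\alpha$, $U\subseteq(0,\infty)$ an open interval containing $u$, and $F_N$ decreasing $[0,1]$-valued functions. Assume that $b_w(F_N,x)\to0$ uniformly in $x\in V$ and $w\in U$, and that $E[F_N(I^w)]\to\alpha(w)$ at each continuity point $w\in U$ of $\alpha$. Then $F_N(I^u)$ and $F_N(X_{[0,u\thit]})$ converge in probability to $\alpha(u)$.
\end{lemma}

\begin{proof}
Given $\e>0$, choose continuity points $v_1<v_2<u<v_3<v_4$ in $U$ with $\alpha(v_1)-\alpha(v_4)<\e$. By Corollary \ref{c2.4}, there are levels $w_N\in[v_3,v_4]$ with $\var(F_N(I^{w_N}))\to0$. The mean of $F_N(I^{w_N})$ is at least $E[F_N(I^{v_4})]$, which tends to $\alpha(v_4)>\alpha(u)-\e$. Since $F_N(I^{v_3})\ge F_N(I^{w_N})$, it follows that
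\[
P[F_N(I^{v_3})\le\alpha(u)-\e]\to0 .
\]
The same reasoning on $[v_1,v_2]$ shows that $P[F_N(I^{v_2})\ge\alpha(u)+\e]\to0$. The claim for $I^u$ follows by monotonicity. The claim for the walk follows from Proposition \ref{p1.2}, applied to the indicator functions of $\{F_N\le\alpha(u)-\e\}$ and $\{F_N<\alpha(u)+\e\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
By transitivity, $P[\rho(o,I^v)\ge\eta]\ge E[\rho_1(I^v)]-\eta$. Hence
\begin{equation}\label{4.2}
\mbox{if $\alpha(v)>0$, then (\ref{3.7}) holds with $\eta=\alpha(v)/3$, for large $N$.}
\end{equation}
We deduce that
\begin{equation}\label{4.3}
E[\rho_2(I^w)]\to0,\quad\mbox{at each continuity point $w$ of $\alpha$.}
\end{equation}
Indeed, when $\alpha(w)=0$ this follows from $\rho_2\le\rho_1$. Otherwise $\alpha(v)>0$ for some $v>w$, and Theorem \ref{t3.5} applies.

We now prove i). The functions $\rho_1$ and $\rho_1+\rho_2$ are invariant, $[0,1]$-valued and decreasing. For the second one, note that when $B\subseteq B'$, any two components of $V\setminus B'$ are contained in at most two components of $V\setminus B$. By (\ref{3.4}), their influences tend to zero, uniformly over levels bounded away from $0$. By (\ref{4.3}), both functions satisfy the assumptions of Lemma \ref{l4.2}. So both converge to $\alpha(u)$, for the cloud and for the walk, and i) follows.

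For ii), fix $\eta\in(0,\alpha(u))$ and consider
\[
F_N(B)=|S_N|^{-1}\sum_{y\in S_N}1\{\rho(y,B)\ge\eta\}.
\]
By (\ref{1.5}) and (\ref{4.1}), $|L_K|/|S_N|\to0$ for each $K$. Lemma \ref{l3.1} then shows that the influences of $F_N$ tend to zero, uniformly over levels bounded away from $0$. By transitivity, $E[F_N(I^w)]=E[\sum_i\rho_i(I^w)1\{\rho_i(I^w)\ge\eta\}]$. In view of the previous paragraph, this tends to $\alpha(w)$ at each continuity point $w$ with $\alpha(w)>\eta$, and so at each continuity point near $u$. By Lemma \ref{l4.2}, $F_N(X_{[0,u\thit]})\to\alpha(u)$ in probability. By i), with probability tending to one, $C$ is the only component of density at least $\eta$. This proves ii).

For iii), suppose that $\alpha(v)>0$, and let $\e>0$. By (\ref{4.2}) we can apply Proposition \ref{p3.4} to the levels $v/2$ and $v$, and obtain $S$ and $D$. Let $u\le v/2$. With probability at least $1-\e-2uD$, the sets $\theta S$ and $\theta'S$ are disjoint from $I^u$ and are joined in $V\setminus I^u$, so that $\theta o\leftrightarrow\theta'o$. Averaging over $\theta$ and $\theta'$, and using $\rho_1\ge\Phi$, we find $\alpha(u)\ge1-\e-2uD$. We let $u$, and then $\e$, tend to zero.

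It remains to prove (\ref{0.4}). Its integrand is at most $2P[H_o>u\thit]$. By (\ref{1.2}) and the Markov property, this decays exponentially in $u$, uniformly in $N$. By i), any subsequence has a further subsequence along which the integrand tends to zero for all but countably many $u$. Dominated convergence completes the proof.
\end{proof}

When (\ref{0.2}) fails, the walk has a positive chance to miss a macroscopic connected set for a long time. This prevents concentration.

\begin{proposition}\label{p4.3}
For each $R\ge1$ there is a $c(R)>0$ such that when $r\le R$ and $|V|\ge4R+1$,
\begin{equation}\label{4.4}
\int_0^\infty\var\big(\rho_1(X_{[0,u\thit]})\big)\,du\ge c(R).
\end{equation}
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_2$, so that $\lambda\le R/\thit\le1/2$. Let $\Pi$ be the transition matrix and $\pi$ the uniform distribution. Let $D$ and $D'$ be connected components of $\{\varphi_2>0\}$ and of $\{\varphi_2<0\}$, and set $f=\varphi_21_D$. Since $\varphi_2\le0$ at the outer neighbors of $D$, we have $\Pi f\ge(1-\lambda)f$ on $V$. It follows that $\sum_yp_t(x,y)f(y)\ge e^{-\lambda t}f(x)$. For $t=\thit$, (\ref{1.1}) gives $|V|p_t(x,y)\le1+\sum_{i\ge2}(\lambda_it)^{-1}=2$. Therefore
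\begin{equation}\label{4.5}
\max f\le2e^R\,\pi(f).
\end{equation}
In particular $\pi(D)\ge e^{-R}/2$, and likewise $\pi(D')\ge e^{-R}/2$. Iterating the inequality $1_D\Pi f\ge(1-\lambda)f$, and using (\ref{4.5}) again, we see that
\[
P[X_{[0,u\thit]}\subseteq D]\ge(1-\lambda)^{u\thit}\,\frac{\pi(f)}{\max f}\ge\frac12\,e^{-(2u+1)R}.
\]
On this event $D'$ is vacant, and $\rho_1(X_{[0,u\thit]})\ge e^{-R}/2$. On the other hand, $E[\rho_1(X_{[0,u\thit]})]\le P[H_o>u\thit]\le1/u$. For $u\ge4e^R$, the integrand in (\ref{4.4}) is thus at least $e^{-(2u+3)R}/32$.
\end{proof}

\begin{remark}\label{r4.4}\rm ~

\medskip\noindent
1) In the setting of Theorem \ref{t4.1}, let $u_c=\sup\{u:\,\alpha(u)>0\}$, with $\sup\emptyset=0$. For the cloud, (\ref{4.2}) and Theorem \ref{t3.5} show that $\rho_2(I^u)\to0$ in probability at every $u\ne u_c$. The other jumps of $\alpha$ are excluded in Theorem \ref{t4.1} i) because Proposition \ref{p1.2} shifts the level slightly. We expect that $\alpha$ is continuous on $(0,u_c)$, which would make $u_c$ the only exceptional value for the walk as well, but we have not proved this.

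\medskip\noindent
2) Proposition \ref{p4.3} concerns the concentration of $\rho_1$ only. Without (\ref{0.2}), uniqueness may still hold, as it does on a cycle, where the vacant set is an arc. \hfill $\square$
\end{remark}

\end{document}
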